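\documentclass[submission, Phys]{SciPost}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\begin{center}{\Large \textbf{Exact quantization of the measurable charge in a bosonic Laughlin liquid, for arbitrary pinning potentials and finite-energy excitations}}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Abstract}
{\bf
Small bosonic Laughlin states can now be prepared in quantum-gas microscopes, and simulations indicate that suitable potential dips and bumps bind charges close to $\pm1/2$. Here we prove that the quantization is exact and is not tied to particular potentials or trial states. We study bosons with contact interactions in the lowest Landau level of a large sphere. In every state with bounded interaction energy, and with a bounded number of atoms more or less than the $\nu=1/2$ Laughlin state, the excess density converges to finitely many point charges that are multiples of $1/2$. The statement concerns the full distribution of outcomes. A position snapshot shows these charges plus a universal Gaussian noise, which a suitable counting window makes arbitrarily small. The result covers true quasiparticle states and the ground states of local potentials of any shape, sign and strength. No screening or gap hypothesis is made.
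}

\vspace{10pt}
\noindent\rule{\textwidth}{1pt}
\tableofcontents
\noindent\rule{\textwidth}{1pt}

\section{Introduction}
Fractional quantum Hall states of a few bosons are now available in quantum simulators with single-particle resolution. Laughlin and Pfaffian states have been prepared with ultracold atoms \cite{Leonard,Kwan}, and pinned quasiholes have been imaged on a superconducting processor \cite{Dut}. In such systems, fractional charge can be sought simply by counting particles.

For the Harper-Hofstadter model at flux $1/4$, Wang, Dong and Eckardt \cite{WDE}, extending Ref.~\cite{Rac}, found numerically that the mean charge near a dip or a bump has plateaus close to $\pm1/2$. They found the same charges after flux insertion; see Ref.~\cite{Wang26} for recent related simulations. Such calculations test selected potentials. A mean value also cannot distinguish a sharp charge $1/2$ from an equal mixture of $0$ and $1$ \cite{KS}. Laughlin's plasma argument \cite{Laughlin} assumes screening and applies to trial states, and no exact wave function is known for a quasiparticle bound to a dip.

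Rigorous results include mesoscopic density bounds for zero-energy states \cite{LRY} and central limit theorems that cover the Laughlin state itself \cite{LS,BBNY}. Fractional charge transport has been derived under gap assumptions \cite{BBDF} and on thin cylinders \cite{BSSW}. The Laughlin gap was recently proved for fermions \cite{OAIgap,SK} and for bosons in the plane \cite{ST}. The closest work is Ref.~\cite{OAIstab}, which shows that the fermionic gap survives \emph{weak} potentials. It also bounds extensive observables in zero-energy states by a constant times the number of missing particles. These results do not determine which charges an excited state, or a strong potential, can carry.

In this paper, we answer that question for contact-interacting bosons in the lowest Landau level (LLL), the standard small-flux description of the Harper-Hofstadter-Hubbard model \cite{SDL}. We show that (i) all states of bounded energy near Laughlin filling consist of point charges in $\frac12\mathbb Z$, (ii) these charges can be read from single snapshots, (iii) this applies to every local pinning potential, with exact plateaus wherever the pinned state is gapped, and (iv) an ideal flux insertion shifts the local charge of any such state by exactly $1/2$. We work on the sphere in the limit of many atoms, and make no claim about lattice corrections at flux $1/4$ or about edges.

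\section{Model}
Take $N$ bosons in the LLL of the unit sphere with $M$ flux quanta \cite{Haldane}. The one-particle space $\hh$ has spin $M/2$ and consists of the homogeneous polynomials of degree $M$ in a unit spinor $\xi$. We normalize $\int dx=1$ and write $\bar f=\int f\,dx$.

For an axis $x$, let $\ket k$, $0\le k\le M$, be the orbital with angular momentum $M/2-k$, and let $a_k$ annihilate it. If $\theta$ is the angle from $x$, then $t=\sin^2(\theta/2)$ has the law ${\rm Beta}(k+1,M-k+1)$ in $\ket k$. The orbital $k=0$ is the coherent state $\ket x$, with occupation $\hat n(x)$. The Hamiltonian is
\begin{gather}
H=\sum_{i<j}\pi_{ij}=\frac{2M+1}{2}\int \hat n(x)\big(\hat n(x)-1\big)dx=\sum_{s=0}^{2M}b_s^\dagger b_s,\\
b_s=\frac1{\sqrt2}\sum_{k+k'=s}c_{kk'}a_ka_{k'},\qquad c_{kk'}=\Big[\tbinom Mk\tbinom M{k'}\big/\tbinom{2M}{s}\Big]^{1/2}.\label{bs}
\end{gather}
Here $\pi$ projects two atoms onto the spin-$M$ space $\cP$, whose basis states we call $\ket s$.

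Let $[\xi,\xi']$ be the determinant of two spinors, and let $\Psi_L\propto\prod_{i<j}[\xi_i,\xi_j]^2$ be the normalized Laughlin state. Put
\begin{equation}
p(\xi)=\prod_{i=1}^N\sqrt e\,[\xi,\xi_i],\qquad N_0=\frac M2+1,\qquad n=2(N_0-N).
\end{equation}
The factor $\sqrt e$ ensures $\int\log|p|\,dx=0$. Zero modes of $H$ exist for $n\ge0$. They are the products $F(p)\Psi_L$, with $F$ a homogeneous polynomial of degree $n$ in the coefficients of $p$ \cite{Haldane,RR}.

We count atoms with a \emph{window} $f$, by which we mean a real polynomial on the sphere, independent of $M$. Let $T_f=(M+1)\int f(x)\proj x\,dx$ be its LLL projection and $A_f=\sum_iT_f^{(i)}$. The accumulated charge in a snapshot $x_1,\dots,x_N$ and its projected version are
\begin{equation}
Q_f=\sum_if(x_i)-N_0\bar f,\qquad \hat Q_f=A_f-N_0\bar f .
\end{equation}
They have the same mean, which is the smooth analogue of the quantity computed in Ref.~\cite{WDE}.

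\begin{theorem}\label{main}
Let $\Psi_M$, $M\to\infty$, be normalized states for which $|N-N_0|$ and $\av H$ are bounded. There are a subsequence and a random measure
\[
q=\sum_aq_a\delta_{y_a},\qquad q_a\in\tfrac12\mathbb Z,
\]
with almost surely finitely many terms, such that for every window
\begin{equation}
\hat Q_f\to q(f)=\sum_aq_af(y_a),\qquad Q_f\to q(f)+G_f\label{limit}
\end{equation}
in distribution. Here $G_f$ is a centered Gaussian of variance $\frac12\int|\nabla f|^2dx$, independent of $q$.
\end{theorem}

Below, $M$ is large, and constants $C,c>0$ are independent of $M$. A window is \emph{zonal} if it depends only on $t$ for some axis. Zonal windows span all windows. For them $T_f\ket k=g(k/M)\ket k$, where $g$ is a polynomial of bounded degree whose coefficients differ from those of $f(t)$ by $O(1/M)$. For any window of degree $d$ and any axis $x$,
\begin{equation}
T_f\text{ changes $k$ by at most $d$},\qquad \|(T_f-f(x))\ket k\|\le C_kM^{-1/2}.\label{loc}
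\end{equation}
For smooth $f,g$ and a stereographic coordinate $z$, we use the standard facts \cite{BMS} that $\|T_f\|\to\|f\|_\infty$ and
\begin{equation}
T_fT_g=T_{fg}-M^{-1}T_{(1+|z|^2)^2\partial f\bar\partial g}+O(M^{-2}).\label{toep}
\end{equation}
Windows of degree at most $d$ correspond to tensor operators of rank at most $d$. Hence, for windows,
\begin{equation}
[\hat Q_f,\hat Q_g]=iM^{-1}\hat Q_h,\label{comm}
\end{equation}
where $\bar h=0$ and $h$ has bounded degree and coefficients.

\section{Ground state properties}\label{gs}
We first treat the whole zero-energy space of $H$. Define $B\Psi=\sum_s\ket s\otimes b_s\Psi$, so that $H=B^\dagger B$. Set $R=B^\dagger HB=\sum_sb_s^\dagger Hb_s$ and $H_K=\sum_{s\le K}b_s^\dagger b_s$. Appendix~\ref{appB} derives the next lemma from a planar inequality of Seidel and Tang \cite{ST}.

\begin{lemma}\label{local}
For every $\varepsilon>0$ there are $K$ and real numbers $\zeta_0,\dots,\zeta_K$ with $\sum\zeta_s^2=1$ such that, for large $M$ and any particle number,
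\begin{equation}
H^2-R+\tfrac35R_{\rm loc}\ge\tfrac3{250}H-\varepsilon(H+R),\qquad
R_{\rm loc}=(2M+1)\int\sum_s\zeta_s^2\,b_s^\dagger H_{4K}b_s\,dx.\label{locineq}
\end{equation}
The integral is over the axis.
\end{lemma}

Schur's lemma gives $(2M+1)\int\proj s\,dx=1$ on $\cP$, so $0\le R_{\rm loc}\le R$. The choice $\varepsilon=1/500$ yields
\begin{equation}
H^2\ge\tfrac1{100}H+\tfrac13R.\label{gap}
\end{equation}
In particular, the gap is at least $1/100$. We claim no novelty for a gap on the sphere: Ref.~\cite{ST} reports a candidate proof of a larger one by Shen, which we do not use.

For spinors $\omega_a$ at points $w_a$, let $\Psi_\omega=\Psi_L\prod_{a=1}^np(\omega_a)$ be the unnormalized quasihole state. The following estimates are proved in Appendix~\ref{appC}.

\begin{lemma}\label{plasma}
There is a $C$, depending only on $n$, with these properties for large $N$.

(a) If $\bar\varphi=0$ and $\|\varphi\|_{C^2}\le\sqrt N$, then
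\[
\int|\Psi_\omega|^2e^{\sum_i\varphi(x_i)}\le N^Ce^{-\frac12\sum_a\varphi(w_a)}\int|\Psi_L|^2e^{\sum_i\varphi(x_i)} .
\]

(b) Every normalized zero mode equals $\int c(\omega)\Psi_\omega\,d\omega$ with $|c|\le N^C$.
\end{lemma}

For later use, we add $r$ \emph{reservoir atoms}. They contribute to $\hat Q_f$ but not to $H$. Let $\mathcal Z$ be the zero-energy space, and let $\Omega$ be the compact set of measures $q=\sum_{j=1}^r\delta_{y_j}-\frac12\sum_{a=1}^n\delta_{w_a}$.

\begin{proposition}\label{zero}
Fix $n$ and $r$. Let $\Xi_M$ be unit vectors in $\mathcal Z\otimes\hh^{\otimes r}\otimes\mathcal K$, where $\mathcal K$ is any auxiliary Hilbert space. Along a subsequence there is a random $q\in\Omega$ with $\hat Q_f\to q(f)$ in distribution for all windows.
\end{proposition}

\begin{proof}
\emph{Step 1: the Laughlin state.} Work at flux $M-n$. Let $f$ be zonal with $\bar f=0$, and let $|\lambda|\le M^{1/6}$. Put $\Psi_\lambda=e^{\lambda A_f/2}\Psi_L$ and $Z(\lambda)=\|\Psi_\lambda\|^2$. In the notation of Lemma~\ref{smooth}(a), $b_s[e^{-\lambda m/2}]\Psi_\lambda=0$. So $H$ and $H[1-e^{-\lambda m/2}]$ have the same expectation in $\Psi_\lambda$, and that lemma gives $\av{\Psi_\lambda,H\Psi_\lambda}\le C\lambda^2Z(\lambda)/M$.

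The zero mode is unique, and $\av{\Psi_L,\Psi_\lambda}=Z(\lambda/2)$. The gap therefore implies
\[
Z(\lambda)-Z(\lambda/2)^2\le C\lambda^2Z(\lambda)/M .
\]
Thus $\log Z(\lambda)\le2\log Z(\lambda/2)+C\lambda^2/M$. We iterate this, as in Ref.~\cite{AS}. Rotation invariance gives $Z'(0)=0$, so $Z(\lambda)\le e^{C\lambda^2/M}\le2$.

\emph{Step 2: localized charges.} Take $\lambda=\pm M^{1/6}$ and $\varphi=\lambda f-\lambda^2|\nabla f|^2/(2M)$. In each orbital, $t$ is an order statistic of uniform variables. It has sub-Gaussian fluctuations of size $M^{-1/2}$ and variance $\av t(1-\av t)/M+O(M^{-2})$. Since $|\nabla f|^2=t(1-t)f'(t)^2$, we obtain, uniformly in $k$,
\[
\log\av{e^\varphi}_k=\av\varphi_k+\tfrac12{\rm Var}_k\,\varphi+O(|\lambda|^3M^{-3/2})=\lambda\av f_k+O(1/M).
\]
This holds at both fluxes $M$ and $M-n$. The diagonal operators $e^{\lambda A_f}$ and $T_{e^\varphi}^{\otimes N}$ thus agree up to a bounded factor. Lemma~\ref{plasma}(a), applied to $\varphi-\bar\varphi=\lambda f+o(1)$, and Step 1 give
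\[
\av{\Psi_\omega,e^{\lambda A_f}\Psi_\omega}\le C_fN^Ce^{-\frac\lambda2\sum_af(w_a)} .
\]
For a reservoir atom, $\av{y|e^{\lambda T_f}|y}\le Ce^{\lambda f(y)}$, because $k$ is binomial in a coherent state.

Set $\Phi_q=\Psi_\omega\otimes\ket{y_1}\cdots\ket{y_r}$ and $D_f=\hat Q_f-q(f)$. Adding a constant to $f$ leaves $D_f$ unchanged. Using both signs of $\lambda$, we find for all zonal $f$ and all $j\ge0$
\begin{equation}
\|D_f^j\Phi_q\|\le C_{f,j}M^{C_0-j/6},\label{mom}
\end{equation}
uniformly in $q$. The exponent $C_0$ depends only on $n$.

\emph{Step 3: products of different windows.} Let $\theta_j$ be the infimum of those $\theta$ for which every word $D_{f_1}\cdots D_{f_j}$ obeys $\sup_q\|D_{f_1}\cdots D_{f_j}\Phi_q\|=O(M^\theta)$. Trivially $\theta_j\le C_0+j$. By linearity it suffices to consider zonal $f_i$.

Hurwitz \cite{Hurwitz} showed that $j^{-1}\sum_iu_i^{2j}-u_1^2\cdots u_j^2$ is a sum of squares of real forms of degree $j$. Substitute $u_i=D_{f_i}$. By Eq.~\eqref{comm}, reordering produces $M^{-1}$ times words of length $2j-1$ or $2j-2$, with bounded coefficients. Take the expectation in $\Phi_q$, drop the squares, and use Eq.~\eqref{mom} and the Cauchy-Schwarz inequality:
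\[
2\theta_j\le\max\{2C_0-j/3,\ \theta_j+\theta_{j-1}-1,\ 2\theta_{j-1}-1\}.
\]
Induction gives $\theta_j\le C_0-j/6$.

\emph{Step 4: arbitrary superpositions.} Let $\cO$ be a fixed noncommutative polynomial in the $\hat Q_f$. Replacing $\hat Q_f$ by $q(f)$ turns it into a function $\rho$ on $\Omega$. For $S=\cO^\dagger\cO$, the difference $S-|\rho(q)|^2$ is a bounded combination of nonempty words. As functions of $S$, we have $(S-\|\rho\|_\infty^2)_+\le|S-|\rho(q)|^2|$. Step 3 then gives
\[
\big\|(S-\|\rho\|_\infty^2)_+^j\,\Phi_q\big\|=O(M^{C_0+1-j/6}).
\]
The operator on the left no longer depends on $q$. By Lemma~\ref{plasma}(b) and the coherent-state resolution of $\hh^{\otimes r}$, each unit vector $\Xi\in\mathcal Z\otimes\hh^{\otimes r}$ is a superposition of the $\Phi_q$ with total coefficient at most $M^{C_1}$. Choose $j>6(C_0+C_1+1)$. Then $\|(S-\|\rho\|_\infty^2)_+^j\Xi\|\to0$, and Jensen's inequality yields
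\[
\|\cO\Xi\|\le\|\rho\|_\infty+o(1).
\]
This bound is uniform in $\Xi$, so it also holds with $\mathcal K$ present.

Along a diagonal subsequence, $\rho\mapsto\lim\av{\Xi_M,\cO\Xi_M}$ is therefore well defined, unital and of norm one. By the Stone-Weierstrass and Riesz theorems, it is a probability measure on $\Omega$. All moments of $\hat Q_f$ converge to those of the bounded variable $q(f)$, which implies convergence in distribution.
\end{proof}

\section{Effect of finite interaction energy}\label{cool}
Excited states have no known polynomial description. We reduce them to Proposition~\ref{zero} by moving a few atoms into the reservoir \emph{at their own positions}. This removes the energy and preserves the charge distribution. Lowering the energy by extracting a pair and then depleting its neighborhood is an idea of Ref.~\cite{OAIstab}, where it is carried out for fermions. We need a bosonic version that also commutes asymptotically with $\hat Q_f$.

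Fix $0<\varepsilon\le10^{-3}$. Take $K$ and $\zeta(x)=\sum_s\zeta_s^{\vphantom2}\proj s$ from Lemma~\ref{local}. Let $J(x)$ be the loss map of Appendix~\ref{appA} at a scale $K'\ge2K$, with $\sigma=0$ on $[0,1]$ and $\sigma=1$ on $[2,\infty)$. By Eq.~\eqref{loss}, a large enough $K'$ gives
\begin{equation}
J^\dagger HJ\le H-H_{4K}+\varepsilon(1+H).\label{JHJ}
\end{equation}
With $\cG=(1+H)^{-1}$, define
\begin{equation}
(X\Psi)(x)=\sqrt{2M+1}\,\big(\zeta(x)\otimes J(x)\big)B\Psi,\qquad \cC=(1-H)\cG\ \oplus\ 2X\cG .
\end{equation}
The extracted pair belongs to the reservoir, and $x$ is kept as an auxiliary label. Since $X^\dagger X=H$, the map $\cC$ is an isometry. It sends zero modes unchanged into the first summand.

\begin{lemma}\label{step}
The mean number of atoms moved by $\cC$ is at most $C_\varepsilon$. On states with at most $M$ atoms,
\begin{equation}
\cC^\dagger H\cC\le H-\tfrac1{25}H\cG^2+24\varepsilon,\qquad
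\|\hat Q_f\cC-\cC\hat Q_f\|\le C_{\varepsilon,f}M^{-1/2}.\label{cooling}
\end{equation}
\end{lemma}

\begin{proof}
Equations \eqref{JHJ}, \eqref{locineq} and $R\le3H^2$ give
\[
X^\dagger HX\le R-R_{\rm loc}+\varepsilon(H+R)\le(1+6\varepsilon)H^2-\tfrac1{100}H .
\]
The energy bound follows from $(1-H)^2+4H=(1+H)^2$. Next,
\begin{equation}
B^\dagger(1+H)B=H+R\le3(1+H)^2 .\label{BHB}
\end{equation}
Together with Lemma~\ref{dens}, this bounds the mean number of moved atoms.

For the commutator we may take $f$ zonal, of degree $d$. Write $B=\pi B_0$, where $B_0$ singles out two atoms, multiplies by $\binom N2^{1/2}$, and commutes with $A_f$. With $m$ as in Lemma~\ref{smooth}(a), we have $[A_f,B]=(m\pi-\pi m)B_0$. Here $\|m\pi\|\le C/M$ by Eq.~\eqref{hoef}, and $\|\pi mB_0\Psi\|^2=\av{H[m]}$. Hence $\|[A_f,B]\cG^{1/2}\|\le CM^{-1/2}$. Using $H=B^\dagger B$ and $[A_f,\cG]=-\cG[A_f,H]\cG$, we get
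\begin{equation}
\|\cG^{1/2}[A_f,H]\cG^{1/2}\|+\|\cG^{-1/2}[A_f,\cG]\|\le CM^{-1/2}.\label{AH}
\end{equation}

By Eq.~\eqref{loc}, $[A_f,\zeta(x)]$ has norm $O(M^{-1/2})$ and vanishes on pair states with $s>K+d$. The beam splitter $J(x)$ extends to a one-particle unitary on $\hh\oplus\hh$ that is the identity for $k>2K'$. Conjugation by it changes $T_f\oplus T_f$ by an operator of norm $O(M^{-1/2})$, supported on $k\le2K'+d$. Thus
\[
\|[A_f,J]\Phi\|\le CM^{-1/2}\|\hat N_{2K'+d}\Phi\|\le CM^{-1/2}\|\cG^{-1/2}\Phi\| .
\]
Integrate over $x$, using $(2M+1)\int\proj s\,dx=1$ and Eq.~\eqref{BHB}. The three commutators together give $\|[A_f,X]\cG\|\le CM^{-1/2}$. The terms $X[A_f,\cG]$ and $[A_f,(1-H)\cG]=2[A_f,\cG]$ are controlled by Eq.~\eqref{AH}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $N-N_0$ is constant and $\av H\le E$. Apply maps $\cC_1,\cC_2,\dots$ with $\varepsilon_j=2^{-j}10^{-3}$, using a fresh reservoir each time. For any fixed number $L$ of steps and large $M$, Lemma~\ref{step} gives
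\[
\av H_j\le E+1\quad(j\le L),\qquad\sum_{j<L}\av{H\cG^2}_j\le25(E+1).
\]
Let $p_j$ be the probability of nonzero energy after step $j$. It does not increase with $j$. By the gap, $p_j\le(E+1)/\Lambda+C\Lambda\av{H\cG^2}_j$ for all $\Lambda\ge1$. With $\Lambda=\sqrt L$ we get $p_L\le C(E+1)/\sqrt L$.

Let $\Xi_{j,r}$ be the component that reaches zero energy at step $j\ge0$ with $r$ atoms in the reservoir. A component can enter the kernel only through a second summand, and afterwards it stays in first summands. Different $(j,r)$ therefore lie in orthogonal subspaces that are invariant under $\hat Q_f$. By Eq.~\eqref{cooling},
\[
\av{\Psi_M,e^{i\hat Q_f}\Psi_M}=\sum_{j\le L}\sum_r\av{\Xi_{j,r},e^{i\hat Q_f}\Xi_{j,r}}+O(L^{-1/4})+O_L(M^{-1/2}).
\]
Choose a diagonal subsequence along which all weights $\|\Xi_{j,r}\|^2$ converge, and along which Proposition~\ref{zero} applies to each component of positive limiting weight. For fixed $L$ the mean of $r$ is bounded, and $p_L\to0$. So the limiting weights sum to one. The corresponding mixture of laws defines $q$, and $\av{e^{i\hat Q_f}}\to\mathbb E\,e^{iq(f)}$ for all windows. This proves the first limit in Eq.~\eqref{limit}.

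For snapshots, put $U(s)=T_{e^{isf}}$ and $v=|\nabla f|^2$. Equation~\eqref{toep} gives $U'=(iT_f-sT_v/M)U+O(M^{-2})$. Since $\|U\|\le1$, the function $y(s)=\av{e^{i(1-s)A_f}U(s)^{\otimes N}}$ obeys
\[
y'(s)=-s\,\av{e^{i(1-s)A_f}M^{-1}A_v\,U(s)^{\otimes N}}+O(1/M).
\]
The variable $\hat Q_v$ is tight and $\hat Q_v/M$ is bounded. Hence, for this or any other window $v$,
\begin{equation}
\|(M^{-1}A_v-\bar v/2)\Psi_M\|\to0.\label{lln}
\end{equation}
Also $\|[A_f,A_v]\|=O(1)$, so $M^{-1}A_v$ can be moved to the left. It follows that $y'=-s\bar vy/2+o(1)$ on $[0,1]$, that is,
\[
\av{e^{iQ_f}}=e^{-\bar v/4}\av{e^{i\hat Q_f}}+o(1).
\]
This proves the second limit.
\end{proof}

\section{Fractional charges at pinning potentials}
Consider $H_V=H+VW$, where $W=(M+1)\int u_M(x)\hat n(x)\,dx$ is a projected potential and $V$ is any fixed real number. We require only that $u_M$ is real, $|u_M|\le1$ and $M\int|u_M|\,dx\le C$. This includes any fixed number of dips and bumps of arbitrary shape, each covering a bounded number of flux quanta.

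\begin{corollary}
Let $|N-N_0|$ be bounded.

(a) Theorem~\ref{main} applies to all ground states of $H_V$.

(b) Suppose that for $V$ in a compact interval the ground state is unique, with a gap $\Delta>0$ independent of $M$ and $V$. Then ${\rm Var}\,\hat Q_f=O(1/M)$. Along a subsequence, $\av{Q_f}\to q(f)$ with one nonrandom half-integer configuration $q$ on the entire interval.

(c) For $N=N_0$, part (b) holds with $q=0$ on some interval $|V|\le V_c$, $V_c>0$.
\end{corollary}

\begin{proof}
(a) Since $\hat n\le\delta\,\hat n(\hat n-1)/2+C_\delta$, we have $\pm W\le\delta H+C_\delta$ for every $\delta>0$. Thus $H/2-C\le H_V\le3H/2+C$. It remains to bound the lowest eigenvalue $E_N$ of $H$, which vanishes for $N\le N_0$. We have $[b_s,a_k^\dagger]=\sqrt2c_{k,s-k}a_{s-k}$ and $\sum_kc_{kk'}^2=(2M+1)/(M+1)$. For normalized $\Psi$, these give
\[
\sum_k\av{a_k^\dagger\Psi,Ha_k^\dagger\Psi}\le2(N+M)\av H+8N,\qquad\sum_k\|a_k^\dagger\Psi\|^2=N+M+1 .
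\]
Hence $E_{N+1}\le2E_N+8$, and $E_N$ is bounded.

(b) Equation~\eqref{loc} and Lemma~\ref{dens} give $\pm i[A_f,\hat n(x)]\le CM^{-1/2}(1+H)$. So the first bound in Eq.~\eqref{AH} also holds for $[A_f,H_V]$. Let $\Psi$ be the ground state, $E_V$ its energy, and $\Phi=(\hat Q_f-\av{\hat Q_f})\Psi$. Put $\mathcal E=\av{\Phi,(H_V-E_V)\Phi}\ge\Delta\|\Phi\|^2$. Then
\[
\mathcal E=\av{\Phi,[H_V,A_f]\Psi}\le CM^{-1/2}\|\cG^{-1/2}\Phi\|\le CM^{-1/2}\sqrt{\mathcal E}.
\]
Thus $\|\Phi\|^2=O(1/M)$. With Theorem~\ref{main}, this makes $q$ nonrandom and gives convergence of the means.

Ground states at $V$ and $V'$ have $H_V$-energies that differ by at most $C|V-V'|$. Their overlap therefore exceeds $1/2$ when $|V-V'|\le c\Delta$. Both are eigenvectors of $\hat Q_f$ up to $O(M^{-1/2})$, so their means agree to that order. Finitely many such steps cover the interval.

(c) By the min-max principle, the gap is at least $(1-|V|)/100-C|V|$. At $V=0$, rotation invariance gives $\av{Q_f}=0$.
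\end{proof}

Part (a) needs no gap of $H_V$. It holds also at the transitions between plateaus, where the mean charge can take intermediate values while individual outcomes stay quantized. For odd $M$, the total charge $N-N_0$ is not an integer, so every outcome contains a fractional $q_a$.

To read out the charge at a point $y$, let the window fall logarithmically from $1$ to $0$ between small radii $r_1<r_2$. The noise variance is then asymptotically $1/[4\ln(r_2/r_1)]$. Polynomial approximation gives windows $f_j$ that tend pointwise to the indicator of $y$, with $\int|\nabla f_j|^2\to0$. Along the subsequence of Theorem~\ref{main}, for every $\delta>0$,
\begin{equation}
\lim_{j\to\infty}\limsup_{M\to\infty}\ {\rm Prob}\big[{\rm dist}(Q_{f_j},\tfrac12\mathbb Z)>\delta\big]=0 .
\end{equation}
The half-integer charge is thus visible in a single snapshot.

\section{Fractional charge pumping}
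Next we insert or extract one flux quantum at a point $x$. We take the idealized ramp that is slow on the cyclotron scale and fast on the interaction scale. It is modeled by Laughlin's orbital shift \cite{Laughlin},
\[
\mathcal U_\pm:\ \ket k_M\mapsto\ket{k\pm1}_{M\pm1}.
\]
Under extraction, atoms with $k=0$ leave the LLL but remain at $x$, and we count them with weight $f(x)$.

\begin{corollary}
For all states in Theorem~\ref{main} and all windows that are zonal about $x$,
\[
\big\|\hat Q_f\,\mathcal U_\pm\Psi_M-\mathcal U_\pm\big(\hat Q_f\mp\tfrac12f(x)\big)\Psi_M\big\|\to0 .
\]
\end{corollary}

\begin{proof}
For $f=t^j$, the eigenvalue of $T_f$ is $\prod_{i=1}^j(k+i)/(M+1+i)$. At $k=-1$ this equals $f(x)$, consistent with our convention. The shift therefore changes $A_f$ by $\pm M^{-1}A_v+O(1/M)$, where $v=(1-t)f'(t)$. By Eq.~\eqref{lln}, this change tends to $\pm\bar v/2=\pm(\bar f-f(x))/2$ on $\Psi_M$. The background $N_0\bar f$ changes by $\pm\bar f/2$.
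\end{proof}

Both signs of the elementary charge are thus created with vanishing fluctuations, whichever bounded-energy excitations were already present.

\section{Conclusion and outlook}
For contact-interacting bosons in the LLL, charge quantization in units of $1/2$ holds in the entire finite-energy sector near Laughlin filling. It holds for individual measurement outcomes and for pinning potentials of either sign and any strength. In this setting, the plateaus seen numerically in Ref.~\cite{WDE} have an exact counterpart.

The theorem does not select the configuration $q$ that a given potential favors. It resolves charges at macroscopic distances and gives no finite-size constants. Extending it to microscopic windows, sharp edges and the lattice at flux $1/4$ remains open.

\begin{appendix}

\section{Density bounds and smooth losses}\label{appA}
Let $\hat N_K$ count the atoms with $k\le K$. Let $P_s$ count the pairs with $k+k'=s$ and spin $M$ or $M-2$.

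\begin{lemma}\label{dens}
With an absolute constant $C$, we have $\hat N_K\le\hat N_K^2\le C(K+1)(K+1+H)$ and $\sum_{s\le K}P_s\le C(K+1+H)$.
\end{lemma}

\begin{proof}
In the spin-$\mu/2$ representation, let $D$ be the cap $t\le2(K+1)/(\mu+2)$. Markov's inequality for the Beta law gives
\begin{equation}
1_{k\le K}\le2(\mu+1)\int_D\proj y\,dy,\label{cap}
\end{equation}
and both sides are diagonal. For $\mu=M$ we may therefore second-quantize and square. The Cauchy-Schwarz inequality gives
\begin{equation}
\hat N_K^2\le8(K+1)(M+1)\int_D\hat n(y)^2dy.\label{NK}
\end{equation}
Now use $\hat n^2\le1+\frac32\hat n(\hat n-1)$.

For pairs, apply Eq.~\eqref{cap} with $\mu=2M$ and $\mu=2M-4$. The coherent pair states at $y$ involve only orbitals $k\le2$ about $y$, so $\sum_{s\le K}P_s\le CM\int_D\hat N_2(y)^2dy$. By Eq.~\eqref{NK}, this is at most $CM\int_{D'}\hat n^2$ for a cap $D'$ of area $O((K+1)/M)$.
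\end{proof}

For a symmetric function $m(k,k')$, define $b_s[m]$ by inserting $m$ into Eq.~\eqref{bs}, and let $H[m]=\sum_sb_s[m]^\dagger b_s[m]$.

\begin{lemma}\label{smooth}
(a) Let $m=g(\frac kM)+g(\frac{k'}M)-2g(\frac s{2M})$, where $g$ gives the eigenvalues of a zonal $T_f$. For $N\le M$ and $|\lambda|\le\sqrt M$,
\[
H[1-e^{\lambda m}]\le C\lambda^2M^{-1}(1+H/M),\qquad H[m]\le CM^{-1}(1+H/M).
\]

(b) Let $\sigma:[0,\infty)\to[0,1]$ be smooth, and constant on $[0,1]$ and on $[2,\infty)$. For $m=\sigma(\frac kK)\sigma(\frac{k'}K)-\sigma(\frac s{2K})^2$, we have $H[m]\le C_\sigma K^{-1}(1+H)$.
\end{lemma}

\begin{proof}
At fixed $s$, the weights $c_{kk'}^2$ are hypergeometric. Hence \cite{Hoeffding}
\begin{equation}
{\rm Prob}(|k-k'|\ge u)\le2e^{-u^2/2s}.\label{hoef}
\end{equation}
The multiplier is even in $k-k'$, so Taylor's theorem writes it as $\beta_s(k-k')^2+\varrho$. The factor $k-k'$ is a component of a vector operator. Thus $(k-k')^2\ket s$ has spin $M$ or $M-2$, and its norm is $O(s)$. The $s$th term of $H[\,\cdot\,]$ is therefore at most
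\[
Cs^2\beta_s^2P_s+2\av{\varrho^2}_s\times(\text{number of pairs with }k+k'=s).
\]

In (a), $\beta_s=O(\lambda M^{-2})$, and Eq.~\eqref{hoef} gives $\av{\varrho^2}_s\le C(\lambda^2+\lambda^4)M^{-4}$. Sum over $s$, using Lemma~\ref{dens} and $N\le M$. Dividing by $\lambda^2$ and letting $\lambda\to0$ gives the bound on $H[m]$.

In (b), $\beta_s=O(K^{-2})$ vanishes for $s>4K$, and $\av{\varrho^2}_s\le CK^{-4}$ for $s\le8K$. For $s>8K$, the multiplier vanishes unless $|k-k'|>s/2$, so $\av{\varrho^2}_s\le2e^{-s/8}$. Bound the pair numbers by $\hat N_{8K}^2$ and $\hat N_s^2$, respectively, and apply Lemma~\ref{dens}.
\end{proof}

The \emph{loss map} $J$ at scale $K$ is the second quantization of the isometry
\[
\ket k\mapsto\sigma(k/K)\ket k\oplus\sqrt{1-\sigma(k/K)^2}\,\ket k ,
\]
whose second summand is the reservoir. In normally ordered operators it replaces $a_k$ by $\sigma(k/K)a_k$. Lemma~\ref{smooth}(b) gives, for $0<\delta\le1$,
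\begin{equation}
J^\dagger HJ\le(1+\delta)\sum_s\sigma(s/2K)^4\,b_s^\dagger b_s+\frac C{\delta K}(1+H).\label{loss}
\end{equation}

\section{Local energy inequality on the sphere}\label{appB}
For an operator $Y$ acting on an extracted pair and one further atom, let $\cS[Y]$ be its sum over all further atoms. In the plane, the pair has a Bargmann coordinate $Z$ and the atom has a coordinate $z$. Let $\hat l$ be the occupation number of the mode $(\sqrt2z-Z)/\sqrt3$, with spectral projections $E_l$. Let $H_{\rm pl}$ be the sum of the contact projectors among the further atoms.

We use the following result of Seidel and Tang, Eqs.~(24) and (29) of Ref.~\cite{ST}. On the full tensor product of the pair space with any number of bosons,
\begin{equation}
1+\cS[Y]+\tfrac{131}{500}H_{\rm pl}\ge\tfrac3{250},\qquad Y=\sum_ly_lE_l,\quad y_l=2(-\tfrac12)^l+\tfrac43\delta_{l1}.\label{ST}
\end{equation}

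\begin{proof}[Proof of Lemma \ref{local}]
\emph{Step 1: algebra on the sphere.} Here $E_l$ projects $\cP\otimes\hh$ onto spin $3M/2-l$. Sorting $H^2=\sum\pi_{ij}\pi_{i'j'}$ by the number of shared indices gives
\[
H^2=H+B^\dagger\cS[\tau]B+R,\qquad\tau=2\,\pi_{12}(23)\pi_{12}=\sum_l\tau_lE_l ,
\]
where $(23)$ exchanges two atoms. In the basis $\ket{s,k}$ we have $\tau\ket{0,l}=2c_{0l}\ket{l,0}$. The extremal vector of $E_l$ is the $l$th power of the difference of the two stereographic coordinates. Its components on $\ket{l,0}$ and $\ket{0,l}$ have the ratio $(-1)^lc_{0l}$. Hence
\[
\tau_l=2(-1)^l\tbinom Ml\big/\tbinom{2M}l,\qquad|\tau_l|\le2^{1-l},\qquad\tau_l\to2(-\tfrac12)^l .
\]
Three bosons cannot have spin $3M/2-1$, so $\cS[E_1]B=0$. The coherent states of $E_l$ have $s+k=l$, which gives $E_l\le(3M+1)\int1_{s\le l}\otimes1_{k\le l}\,dx$. By Lemma~\ref{dens},
\begin{equation}
0\le\cS[E_l]\le C(l+1)^3(1+H).\label{SE}
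\end{equation}

Let $Y'$ be a fixed finite matrix in the basis $\ket{s,k}$ that conserves $s+k$. Place it on the sphere at the axis $x$. By Schur's lemma,
\[
(2M+1)\int Y'(x)\,dx=\sum_l\frac{2M+1}{3M-2l+1}{\rm Tr}(E_lY')\,E_l .
\]
Only boundedly many $l$ occur. Clebsch-Gordan coefficients at fixed indices tend to their planar values. So the coefficient of $E_l$ tends to $y_l'=\frac23{\rm Tr}(E_lY')$, evaluated in the plane.

\emph{Step 2: localization in the plane.} We claim that $\sum_l(l+1)^3|y'_l-y_l|$ can be made arbitrarily small with
\[
Y'=(\zeta\otimes\sigma)Y(\zeta\otimes\sigma),\qquad\zeta_s\propto u^s1_{s\le K},\quad\sum\zeta_s^2=1 .
\]
Here $0<u<1$, and $\sigma$ stands for $\sigma(k/K)$, with $\sigma=1$ on $[0,1]$ and $\sigma=0$ on $[2,\infty)$.

First take $K=\infty$. The second quantization of a $2\times2$ matrix $\mathsf m$ of norm less than one has trace $1/\det(1-\mathsf m)$. The mode $\hat l$ has weight $1/3$ on the pair. Evaluating the determinant gives, for $|\alpha|,|\beta|<1$,
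\[
\tfrac23(1-u^2)\,{\rm Tr}\big(\alpha^{\hat l}u^{\hat s}\beta^{\hat l}u^{\hat s}\big)=\Big[1-\alpha\beta+\frac{1-u}{3(1+u)}(1-\alpha)(1-\beta)\Big]^{-1}=:\Gamma(\alpha,\beta).
\]
Thus $\sum_ly_l'\alpha^l=2\Gamma(\alpha,-\frac12)+\frac43\partial_\beta\Gamma(\alpha,0)$. As $u\to1$, this rational function tends to $\sum_ly_l\alpha^l$ uniformly on $|\alpha|\le3/2$. Cauchy's estimate proves the claim for $K=\infty$.

Now fix $u$. On the blocks $s+k=j\le K$, a finite $K$ changes $Y'$ only by a normalization factor that tends to one. The block $j$ has trace norm at most $Ce^{-cj}$, uniformly in $K$. This is because $|Y|\le2\cdot2^{-\hat l}$, and $u^{\hat s}2^{-\hat l}u^{\hat s}$ is the second quantization of a strict contraction. Since $l\le j$ on that block, the claim holds for all large $K$.

\emph{Step 3: transfer.} Let $\Xi$ be a state of a pair and further atoms on the sphere. Apply $\zeta(x)$ to the pair and the loss map with profile $\sigma$ to the atoms. The result has $s\le K$ and $k\le2K$, and we read it as a planar state. On these orbitals, $H_{\rm pl}-H\le o(1)\hat N_{2K}^2$ as $M\to\infty$. Apply Eq.~\eqref{ST}, then Eq.~\eqref{loss} with $\delta=1$, and Lemma~\ref{dens}. Since $2\cdot\frac{131}{500}<\frac35$,
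\[
\tfrac{247}{250}\zeta^2+\cS[Y'(x)]+\tfrac35\zeta^2\otimes H_{4K}\ge-\big(C/K+o(1)\big)\,\zeta^2\otimes(1+H).
\]
Integrate with $(2M+1)\,dx$. By Steps 1 and 2 and Eq.~\eqref{SE}, the average of $Y'$ can be replaced by $\tau+\frac43E_1$. The total error is at most $\varepsilon(1+H)$ if we choose $u$, then $K$, and then $M$ large. Taking $\Xi=B\Psi$ gives Eq.~\eqref{locineq}.
\end{proof}

\section{Plasma estimates}\label{appC}
\begin{proof}[Proof of Lemma \ref{plasma}]
(a) The conditioning step is a variant of Ameur's Lagrange-polynomial argument \cite{Ameur}. Consider the probability measure proportional to $|\Psi_\omega|^2e^{\sum\varphi(x_i)}$. Let $p_i$ be $p$ without its $i$th factor, and put $G=|p|^4e^\varphi$ and $G_i=|p_i|^4e^\varphi$. Given the other atoms, $x_i$ has density proportional to $|\chi|^2G_i$, where $\chi=\prod_a[\omega_a,\cdot\,]$.

Use a stereographic coordinate $z$ centered at a maximum of $G_i$. On $|z|\le1/N$, the function $G_i$ equals the fourth power of the modulus of a holomorphic function, up to a bounded factor. Cauchy's estimate gives $G_i\ge c\sup G_i$ on $|z|\le c/N$. The integral of $|\chi|^2$ over that disc is at least $cN^{-2n-2}\sup|\chi|^2$. A union bound shows that, with probability at least $1/2$,
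\begin{equation}
G_i(x_i)\ge N^{-2n-4}\sup G_i\quad\text{for all }i.\label{good}
\end{equation}

Let $\ell=\log\sup G$. Since $G\le e^2G_i$, Eq.~\eqref{good} implies
\[
N\ell\le CN\log N+4\sum_{i\ne j}\log\big(\sqrt e\,|[\xi_i,\xi_j]|\big)+\sum_i\varphi(x_i).
\]
Hadamard's inequality for $N$ coherent states of degree $N-1$ gives
\[
\prod_{i\ne j}|[\xi_i,\xi_j]|\le\prod_k\tbinom{N-1}k^{-1}=e^{-N^2/2+O(N\log N)} .
\]
The double sum is therefore at most $CN\log N$. Moreover, $2\Delta\log|p|=\sum_i\delta_{x_i}-N$, and $\int\log G=0$ implies $\int|\log G|\le2\ell$. Hence
\[
\sum_i\varphi(x_i)=\tfrac12\int\Delta\varphi\,(\log G-\varphi)\le C\sqrt N\,\ell+CN .
\]
So $\ell\le C\log N$ on the event \eqref{good}. There $|p(\omega_a)|^2\le N^Ce^{-\varphi(w_a)/2}$ for every $a$. Since this event carries at least half of the integral, (a) follows.

(b) Let $F(p)\Psi_L$ be normalized. Apply the argument above with $n=0$ and $\varphi=0$. With $|\Psi_L|^2$-probability at least $1/2$, a configuration is \emph{good}:
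\[
\sup|p|\le N^C,\qquad|p_i(x_i)|\ge N^{-C}\sup|p_i|\ge N^{-C}\quad\text{for all }i.
\]
By Bernstein's inequality, $|p_i|$ has Lipschitz constant at most $N\sup|p_i|$. The atoms of a good configuration are therefore $N^{-C}$-separated. For $\rho=N^{-C'}$ with $C'$ large, moving each atom within a disc of stereographic radius $\rho$ changes $|\Psi_L|^2$ by at most a factor of $2$.

By Fubini's theorem, some good configuration has a mean of $|F|^2$ at most $4$ over this product of discs. On it, $|F|$ is the modulus of a holomorphic function, up to a bounded factor. Apply the mean-value inequality on polydiscs of radius $(1-1/N)\rho$. Since $(1-1/N)^{-2N}$ is bounded, $|F|\le C$ whenever each atom is within $\rho/N$ of its original position.

On the boundaries of these smaller discs, $|p|\ge N^{-C}$. By Rouch\'e's theorem, any form $p'$ of degree $N$ with $\sup|p'-p|\le N^{-C''}$ has one zero in each of them. It is a multiple of the polynomial associated with these zeros. The factor is at most $\sup|p'|\le N^C$, because that polynomial has supremum at least one. Thus $|F|\le N^C$ on a ball of radius $N^{-C''}$ around $p$.

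For any form $v$, the number $F(v)$ is the top coefficient of $z\mapsto F(p+zv)$. Cauchy's estimate gives $|F(v)|\le N^C$ whenever $\sup|v|\le1$. By polarization, the symmetric $n$-linear form $\tilde F$ of $F$ obeys a bound of the same kind. Finally, $p=(N+1)\int p(\omega)e_\omega\,d\omega$, where $e_\omega(\xi)=\av{\omega,\xi}^N$ has supremum one. Hence (b) holds with $c(\omega)=(N+1)^n\tilde F(e_{\omega_1},\dots,e_{\omega_n})$.
\end{proof}

\end{appendix}

\end{document}
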